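\documentclass[11pt]{amsart}
\usepackage{geometry, amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}

\title{Exotic symplectic hypersurfaces in dimension $6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $d\geq 8$ divisible by $4$, we construct infinitely many symplectic hypersurfaces of degree $d$ in $\CP^3$ which are homeomorphic to the algebraic surface of that degree but pairwise non-diffeomorphic. For $d=8$ they are topologically isotopic to the algebraic surface. We also prove that every closed symplectic $6$-manifold contains infinitely many homologous, homeomorphic and pairwise non-diffeomorphic symplectic hypersurfaces. Both results come from a disconnected curve in a K3 surface which is symplectic for two different forms. An appendix shows how to extend a Liouville hypersurface to a closed one.
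\end{abstract}

\maketitle

\section{Introduction}

By a \emph{symplectic hypersurface} we mean a closed symplectic submanifold of real codimension $2$. This paper asks which smooth manifolds occur as symplectic hypersurfaces in one homology class. In complex geometry there is at most one: the smooth complex hypersurfaces in a given class of a simply connected compact K\"ahler manifold form a connected family. In particular, a smooth algebraic surface $Y^{\alg}_d\subset\CP^3$ is determined up to isotopy by its degree $d$.

In a symplectic $4$-manifold, adjunction fixes the genus of a connected symplectic surface, and the question becomes one about isotopy. Fintushel and Stern \cite{FS99} found infinitely many homologous non-isotopic symplectic tori; see \cite{PPV} for higher genus.

In dimension $6$ the diffeomorphism type itself is at stake. Donaldson's hypersurfaces \cite{Do} of a given large degree are unique up to isotopy by Auroux \cite{Au97}, and a symplectic hypersurface of degree $d\leq 3$ in $\CP^3$ is diffeomorphic to $Y^{\alg}_d$ (see \cite{Hi} and \cite[Appendix A]{Oba}). In the other direction, Oba \cite{Oba} constructed a blow-up of $S^2\times\CP^2$ containing infinitely many homologous symplectic hypersurfaces with distinct fundamental groups. His examples leave open whether finiteness returns once the topology of the hypersurface is fixed. We show that it does not, even in $\CP^3$, and even if the topological isotopy class is that of the algebraic surface.

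\begin{theorem}\label{thm:P3}
Let $d\geq 8$ be divisible by $4$. Then $(\CP^3,\omega_{\mathrm{FS}})$ contains infinitely many symplectic hypersurfaces of degree $d$ which are homeomorphic to $Y^{\alg}_d$ and pairwise non-diffeomorphic. None of them admits a complex structure. For $d=8$, each of them is carried to $Y^{\alg}_8$ by a topological ambient isotopy of $\CP^3$.
\end{theorem}

If one does not ask for simply connected hypersurfaces, the phenomenon is universal.

\begin{theorem}\label{thm:all}
Every closed symplectic $6$-manifold contains infinitely many connected symplectic hypersurfaces which are mutually homologous and homeomorphic, but pairwise non-diffeomorphic. They can be chosen to coincide outside a given Darboux ball. In $\CP^3$, such a family exists in every sufficiently large degree.
\end{theorem}

In higher dimensions the smooth difference disappears and a symplectic one remains.

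\begin{corollary}\label{cor}
For each $k\geq 1$, the manifold $\CP^3\times(S^2)^k$ contains infinitely many symplectic hypersurfaces which are mutually diffeomorphic and topologically isotopic, but pairwise inequivalent under symplectic deformation.
\end{corollary}

We are not aware of earlier examples of homologous symplectic hypersurfaces of a $6$-manifold that are homeomorphic but not diffeomorphic. Our method says nothing about the degrees $4\leq d\leq 7$.

The starting point is Auroux's observation that $T^4$ has disconnected symplectic hyperplane sections; see \cite{Gi}. We build such a curve $B_1\sqcup B_2$ in the quartic K3 surface. A cyclic cover branched along it is a symplectic hypersurface $Y\subset\CP^3$. Reversing the orientation of $B_2$ gives a second symplectic form on $Y$, in the spirit of McMullen--Taubes \cite{MT} and Smith \cite{Sm}. We then twist $Y$ inside $\CP^3$ along an annulus joining $B_1$ to $B_2$. The twist is a version of the braiding of Auroux, Donaldson and Katzarkov \cite{ADK} and of the twisting in \cite{Oba}, and it changes $Y$ by a surgery on a torus. The new point is that this torus is Lagrangian for the \emph{second} form, with a framing that differs by one from the framing of the twist. Hence $n$ twists multiply the Seiberg--Witten invariant of the second canonical class by $1\pm n$. Fintushel and Stern \cite{FS04} used a framing defect in a related way, comparing a Lagrangian framing with a nullhomologous one.

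For Theorem \ref{thm:all}, we place an exact piece of this picture in a Darboux ball and close it up by Donaldson's method. The piece has two convex boundary components, like McDuff's example \cite{Mc}, and the second symplectic form lives on a double cover of the resulting hypersurface.

Section \ref{sec:pre} collects facts on torus surgeries and on hypersurfaces in line bundles. Section \ref{sec:K3} constructs the curve and computes the fundamental group of its complement. Section \ref{sec:main} introduces the twist and proves the results above. The closing-up argument is in Appendix \ref{app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Seiberg--Witten invariants of torus surgeries}

For a closed oriented $4$-manifold $Z$ with $b^+>1$, let $\|\SW(Z)\|$ be the sum of $|\SW(Z,\mathfrak t)|$ over the spin$^c$ structures $\mathfrak t$ with moduli space of expected dimension zero. This is a finite invariant of the oriented diffeomorphism type. If a $4$-manifold $M$ has a boundary component $T^3$ and $\fa\in H_1(T^3)$ is primitive, we write $M(\fa)$ for the result of gluing in $T^2\times D^2$ so that $\del D^2$ goes to $\fa$. We use three known results.

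\begin{itemize}
\item (Taubes \cite{Ta94,Ta95}.) If $(Z,\omega)$ is symplectic with canonical spin$^c$ structure $\fs_\omega$, then $\SW(Z,\fs_\omega)=\pm1$. If $\SW(Z,\fs_\omega+e)\neq0$ and $e\cdot[\omega]=0$, then $e=0$.
\item (Morgan, Mrowka and Szab\'o \cite{MMS}.) Suppose $\del M=T^3$ and $b^+(M)>1$. For each spin$^c$ structure $\fs$ on $M$ with $c_1(\fs)|_{\del M}=0$ there is a homomorphism $f_{\fs}\colon H_1(T^3)\to\Z$ such that
\[
\sum_{\mathfrak t|_M=\fs}\SW(M(\fa),\mathfrak t)=\pm f_{\fs}(\fa).
\]
The sign comes from a homology orientation and does not depend on $\fs$.
\item (Luttinger surgery \cite{ADK}.) Let $\fm$ be a meridian of a Lagrangian torus, and $\fl$ the Lagrangian push-off of an essential simple closed curve on it. The surgery with slope $\fm+q\fl$ has a symplectic form which is unchanged on the exterior and for which the core torus is Lagrangian.
\end{itemize}

\begin{lemma}\label{lem:SW}
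Let $T_1,\dots,T_k$ be disjoint Lagrangian tori in a closed connected symplectic $4$-manifold, with curves $\fm_i,\fl_i$ as above. Suppose that their exterior $M$ has $b^+>1$. If $Z$ is the surgery with slopes $\fa_i=p_i\fm_i+q_i\fl_i$, then $\|\SW(Z)\|\geq|p_1\cdots p_k|$.
\end{lemma}

\begin{proof}
Let $\fs$ be the restriction to $M$ of the canonical spin$^c$ structure. Let $\Phi(\fa_1,\dots,\fa_k)$ be the absolute value of the sum of the invariants of all extensions of $\fs$ to the surgered manifold. These extensions have expected dimension zero, so it suffices to show $\Phi=|p_1\cdots p_k|$.

If all $p_i=1$, the surgered manifold is symplectic. The extensions differ from its canonical structure by combinations of the core tori, which are Lagrangian. Thus $\Phi=1$ by Taubes' theorem.

Assume that $\Phi=|p_1\cdots p_{i-1}|$ whenever $p_i=\dots=p_k=1$. Fix all slopes except $\fa_i$, with $p_j=1$ for $j>i$. Then $\Phi=|f(\fa_i)|$ for a homomorphism $f$, and $|f(\fm_i+q\fl_i)|=|p_1\cdots p_{i-1}|$ for all $q$. This forces $f(\fl_i)=0$, so $\Phi=|p_1\cdots p_i|$. Induction finishes the proof.
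\end{proof}

\subsection{Homeomorphism types of torus surgeries}

\begin{lemma}\label{lem:homeo}
Let $M$ be a compact, simply connected, smooth $4$-manifold with a boundary component $T^3$. Up to homeomorphisms which are the identity on $\del M\setminus T^3$, there are at most two manifolds $M(\fa)$.
\end{lemma}

\begin{proof}
Three disjoint coordinate circles of $T^3$ bound immersed discs in $M$. The three coordinate tori are algebraically dual to these discs and have vanishing mutual intersections and self-intersections. As $\pi_1(M)=1$, their classes are represented by framed immersed spheres with the same properties. By the disc embedding theorem \cite[Section 5.1]{FQ}, the circles bound disjoint flat discs.

Let $Q$ be the union of a collar of $T^3$ and neighborhoods of these discs. It is simply connected, and the duality with the tori shows that its other boundary component is a homology sphere. Each $Q(\fa)$ is simply connected and has a unimodular form of rank $2$. By additivity in the smooth manifold $M(\fa)$, its signature and Kirby--Siebenmann invariant do not depend on $\fa$. So at most two forms occur, and the form determines $Q(\fa)$ relative to its boundary \cite{Fr,Bo}.
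\end{proof}

\subsection{Hypersurfaces in line bundles}

Let $(S,\omega)$ be a closed symplectic $4$-manifold and $\pi\colon N\to S$ a Hermitian line bundle with connection form $\vartheta$. With $w$ denoting the fiber variable, put
\[
\lambda_N=\tfrac12|w|^2\vartheta,\qquad \omega_\eps=\pi^*\omega+\eps\,d\lambda_N .
\]
Multiplication by $\sqrt\eps$ in the fibers pulls $\omega_1$ back to $\omega_\eps$. Near the zero section, $\omega_1$ is the model for a neighborhood of $S$ as a hypersurface with normal bundle $N$.

Let $F=w^r+a_1w^{r-1}+\dots+a_r$, where $a_j$ is a smooth section of $N^{\otimes j}$, and let $d_SF$ be its horizontal covariant derivative. We call $F$ \emph{positive} if
\[
i\,d_SF\wedge\overline{d_SF}\wedge\omega>0\quad\text{wherever } F=\del_wF=0 .
\]
At such points $d_SF$ does not depend on the connection.

\begin{lemma}\label{lem:pos}
If $F$ is positive, then $F^{-1}(0)$ is smooth, represents $r[S]$, and is symplectic for $\omega_\eps$ when $\eps$ is small.
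\end{lemma}

\begin{proof}
Write $\omega_\eps=\omega_h+\eps\omega_v$, where $\omega_v$ is the vertical area form and $\omega_h=\pi^*\omega+O(\eps)$ is horizontal. Then
\begin{equation}\label{eq:pos}
\tfrac i2\nabla F\wedge\overline{\nabla F}\wedge\omega_\eps^2=\bigl(|\del_wF|^2\,\omega_h^2+i\eps\,d_SF\wedge\overline{d_SF}\wedge\omega_h\bigr)\wedge\omega_v .
\end{equation}
On $F^{-1}(0)$ the first term is nonnegative, and the second is positive near the compact set where the first vanishes. So \eqref{eq:pos} is positive on $F^{-1}(0)$ for small $\eps$, which means that $F^{-1}(0)$ is smooth and symplectic. It projects to $S$ with degree $r$.
\end{proof}

\section{Submanifolds from a Kummer surface}\label{sec:K3}

\subsection{A disconnected curve}

Fix integers $\ell\geq1$ and $m\geq2$, and set
\[
\Lambda=\{(x,y)\in\Z^2\mid x+y\in\ell\Z\},\qquad \T=\R^4/(\Z\times\Lambda\times2m\Z),
\]
with coordinates $(\theta,x,y,z)$. Consider the forms
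\[
\eta_1=d\theta\wedge dx+dy\wedge dz,\qquad \eta_2=d\theta\wedge dy+dz\wedge dx .
\]
Let $S$ be the Kummer surface of $\T$, that is, the minimal resolution of $\T/\pm1$, for the complex coordinates $\theta+iz$ and $x+iy$. The form $\eta_1+i\eta_2=d(\theta+iz)\wedge d(x+iy)$ extends to a nowhere vanishing holomorphic form on $S$. Therefore
\[
\omega=\eta_1+\eta_2\quad\text{and}\quad\omega'=\eta_1-\eta_2
\]
are symplectic forms on $S$ inducing the same orientation.

Put $z_j=(2j-1)/8$ for $1\leq j\leq4m$. Let $Z_1$ (resp.\ $Z_2$) be the set of all $\pm z_j+2m\Z$ with $j$ odd (resp.\ even). Define four unions of tori in $\T$ by
\begin{align*}
A_1&=\{y\in\Z,\ z\in Z_1\}, & \Sigma_1&=\{x\in\tfrac12+\Z,\ \theta\in\pm\tfrac18+\Z\},\\
A_2&=\{x\in\Z,\ z\in Z_2\}, & \Sigma_2&=\{y\in\tfrac12+\Z,\ \theta\in\pm\tfrac38+\Z\}.
\end{align*}
They are invariant under $-1$ and avoid its fixed points. The sets $A_1\cup\Sigma_1$ and $A_2\cup\Sigma_2$ are disjoint.

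The first set is a connected nodal curve for the complex coordinates $(\theta+ix,y+iz)$. The second is one for $(\theta+iy,z+ix)$. On complex lines for the $i$-th structure, $\eta_i$ is positive and $\eta_{3-i}$ vanishes. Smooth the nodes equivariantly in small balls, in the usual way, keeping all tangent planes close to complex lines. The results descend to disjoint connected surfaces $B_1,B_2\subset S$. We write $B=B_1\sqcup B_2$.

\begin{lemma}\label{lem:B}
\begin{enumerate}
\item The form $\omega$ is positive on $B$. The form $\omega'$ is positive on $B_1$ and negative on $B_2$. The class $[B_i]$ is Poincar\'e dual to $2[\eta_i]$.
\item If $(\ell,m)=(4r,r)$, then $(S,\omega/2r)$ is symplectomorphic to a smooth quartic in $(\CP^3,\omega_{\mathrm{FS}})$, where lines have area $1$. Moreover $[B]$ is dual to $4rH$, where $H$ is the hyperplane class.
\end{enumerate}
\end{lemma}

\begin{proof}
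By construction $\eta_i>|\eta_{3-i}|$ on $B_i$. Counting tori, $A_1$ is dual to $2\,dy\wedge dz$ and $\Sigma_1$ to $2\,d\theta\wedge dx$, and similarly for $i=2$. This proves (1).

For (2), put $H=[\omega]/2r$. The form
\[
\frac{\omega}{4r}=d\theta\wedge\frac{dx+dy}{4r}+\frac{dy-dx}{2}\wedge\frac{dz}{2r}
\]
is integral on $\T$ and has square $2$. A generic dual cycle together with its negative descends to a cycle in $S$ dual to $H$. So $H$ is integral with $H^2=4$, and it is primitive because the K3 lattice is even. By Yau's theorem and hyperk\"ahler rotation, $\omega$ is a K\"ahler form for another complex structure on $S$. The moduli space of primitively polarized K3 surfaces of degree $4$ is connected \cite[Chapter 6]{Hu}, so Moser's theorem gives the symplectomorphism.
\end{proof}

\subsection{Local model}\label{sec:local}

Write $S^1=\R/\Z$ for the $\theta$-circle. The annulus
\[
\A=S^1\times\{x=y=0,\ \tfrac38\leq z\leq\tfrac58\}
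\]
joins $B_2$ to $B_1$. Near it, put $t=x+y$ and $s=x-y$, so that
\begin{equation}\label{eq:forms}
\omega=d\theta\wedge dt+dz\wedge ds,\qquad\omega'=d\theta\wedge ds+dt\wedge dz .
\end{equation}
Consider the function
\[
u_0=\frac{z-\frac12+is}{\frac18+it}.
\]
Choose $0<\delta\leq1/16$ and $1<R_1<R_0\leq2$. The set $U=S^1\times\{|t|<\delta,\ |u_0|<R_0\}$ embeds in $S$. Let $u$ be the composition of $u_0$ with a radial diffeomorphism $\{|u_0|<R_0\}\to\C$ which is the identity for $|u_0|\leq R_1$. Then
\[
U=S^1\times(-\delta,\delta)\times\C,\qquad B_1\cap U=\{u=1\},\qquad B_2\cap U=\{u=-1\}.
\]
For a constant $R\geq2$ to be fixed later, let $K=S^1\times\{|t|\leq\delta/2,\ |u|\leq2R\}$. This is a regular neighborhood of $\A$ in the pair $(S,B)$. Finally, let $c$ be the ellipse
\[
s=0,\qquad t=\tfrac\delta4\sin\phi,\qquad z=\tfrac12+\tfrac{R_1}{8}\cos\phi .
\]
By \eqref{eq:forms}, the torus $S^1\times c\subset K\setminus B$ is Lagrangian for $\omega'$. The Lagrangian push-off of $c$ is a parallel curve in the plane $\{s=0\}$.

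When $m\geq3$, translation by $2$ in the $z$-direction gives a second copy of this picture. We denote it by $\A_*,U_*,K_*,c_*$.

\subsection{Topology of the complement}

\begin{lemma}\label{lem:pi1}
Let $\A'$ be either $\A$ or, when $m\geq3$, $\A\cup\A_*$.
\begin{enumerate}
\item The group $G=\pi_1(S\setminus(B\cup\A'))$ is cyclic of order dividing $\ell$. It is generated by a meridian of $B_1$, and this element is also a meridian of $B_2$.
\item The core circles of $\A'$ are null-homotopic in $S\setminus B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E\subset\R^4$ be the complement of the preimage of $B\cup\A'$. We first show that $\pi_1(E)$ is abelian.

Remove the balls in which nodes were smoothed. The complement of the smoothed curve in such a ball has fundamental group $\Z$. So putting the ball back adds no generator, and it makes the meridians of the two branches equal. Outside the balls, the preimage of $B$ consists of planes, which we call \emph{sheets}. They project onto the lines of the square grid with vertices $\frac12\Z^2$ in the $(x,y)$-plane. A sheet or a grid line has \emph{type $i$} if it comes from $B_i$. Every edge of the grid has one end where two lines of the same type meet, and one end where lines of different types cross.

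The region over an open square $Q$ is simply connected and can serve as a base point. The square has two sides of type $i$. They are adjacent, and every sheet over one meets every sheet over the other in a node. Hence the meridians of all these sheets, reached directly from $Q$, represent one element $\mu_i(Q)$.

Let $Q$ and $Q'$ share an edge of type $i$, and let $j=3-i$. The sheets cut the wall over this edge into strips, which we call \emph{gates}. Each gate identifies the groups based at $Q$ and at $Q'$. All these identifications take $\mu_i(Q)$ to $\mu_i(Q')$, and consecutive ones differ by conjugation by $\mu_i(Q)^{\pm1}$.

Over one end of the edge, sheets of type $j$ run from a side of $Q$ to a side of $Q'$. Suppose such a sheet misses the preimage of $\A'$. Sliding a meridian along it shows that the gate at its level takes $\mu_j(Q)$ to $\mu_j(Q')$. There always is such a sheet, because $\Sigma_1$, $\Sigma_2$ and the sheets at heights $z_4,z_5,z_6$ miss $\A'$.

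Each square has a side in $\{y\in\Z\}$. For that side, the sheets at heights $z_4$ and $z_6$ give two consecutive gates, separated by the sheet at height $z_5$. Therefore $\mu_1(Q)$ and $\mu_2(Q)$ commute. It follows that \emph{every} gate takes $\mu_1(Q),\mu_2(Q)$ to $\mu_1(Q'),\mu_2(Q')$. Any loop is a succession of passages through gates, so $\mu_1$ and $\mu_2$ are central. They normally generate $\pi_1(E)$, since the preimage of $\A'$ has simply connected complement. Thus $\pi_1(E)$ is abelian.

After deleting a discrete set, $E$ is a regular cover of the complement of the exceptional curves in $S\setminus(B\cup\A')$. So the image of $\pi_1(E)$ in $G$ is a normal subgroup. It contains the meridians of $B$, and these normally generate $G$ because $S\setminus\A'$ is simply connected. Hence $G$ is abelian and generated by $\mu_1$ and $\mu_2$.

For a primitive vector $(a,b)\in\Lambda$, take the torus through the origin spanned by $\del_\theta$ and $a\del_x+b\del_y$. Its quotient by $\pm1$ is a sphere with four cone points. The exceptional curves have simply connected neighborhoods, so this sphere gives a $2$-cycle in $S\setminus\A'$. By Lemma \ref{lem:B}(1), its intersection numbers with $B_1$ and $B_2$ are $a$ and $b$. Thus $\mu_1^a\mu_2^b=1$, and $G$ is a quotient of $\Z^2/\Lambda\cong\Z/\ell$. Taking $(a,b)=(1,-1)$ gives $\mu_1=\mu_2$. This proves (1).

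For (2), move a core circle within $\{|x|,|y|<\frac12\}$, avoiding $B$, to $S^1\times\{(\frac14,-\frac14,0)\}$. The quotient of $S^1\times\{(\tau,-\tau,0)\mid|\tau|\leq\frac14\}$ by $\pm1$ is a disc with two cone points which misses $B$. As before, it gives a null-homotopy in $S\setminus B$.
\end{proof}

\section{Exotic hypersurfaces in a fixed homology class}\label{sec:main}

\subsection{Twisting a branched cover}\label{sec:twist}

Let $r\geq2$. Let $N$ be a line bundle over $S$, or over a compact domain of $S$ containing $K$ in its interior. Let $b$ be a transverse section of $N^{\otimes r}$ whose oriented zero set is $B$, and assume that
\begin{equation}\label{eq:b}
b=u^2-1\quad\text{near $K$, in some trivialization of $N$.}
\end{equation}
The polynomial $F_0=w^r-b$ is positive, and $Y_0=F_0^{-1}(0)$ is an $r$-fold cyclic cover branched along $B$. Near $\pi^{-1}(K)$ it is the product of $S^1$, an interval, and a piece of the curve $C=\{u^2=w^r+1\}$.

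\subsubsection*{A second symplectic form}
Choose a function $\kappa$ on $S$ equal to $1$ near $B_1$, to $-1$ near $B_2$, and to $0$ near $S^1\times c$. On $Y_0$, set
\begin{equation}\label{eq:second}
\omega'_\eps=\pi^*\omega'+\eps\,d(\kappa\lambda_N).
\end{equation}
The form $(\pi^*\omega')^2$ is positive away from the ramification locus and vanishes on it. Along that locus $TY_0=TB\oplus N$, so $\pi^*\omega'\wedge d(\kappa\lambda_N)>0$ there by Lemma \ref{lem:B}(1). Hence $\omega'_\eps$ is symplectic for small $\eps>0$.

\subsubsection*{The torus}
The projection of $c$ to the $u$-plane satisfies
\[
1/u=(\sec\phi+2i\delta\tan\phi)/R_1 ,
\]
which parametrizes a hyperbola with vertices $\pm1/R_1$. So the projection is a figure eight with one transverse double point, at $u=0$. Its lobes encircle $1$ and $-1$ in opposite senses. Thus $c$ lifts to a closed curve $\tilde c\subset(-\delta,\delta)\times C$. The torus $T=S^1\times\tilde c\subset Y_0$ is Lagrangian for $\omega'_\eps$. Let $\fm$ be its meridian and $\fl'$ the Lagrangian push-off of $\tilde c$.

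The two passages of $\tilde c$ through $u=0$ lie on adjacent sheets of $C$. So $\tilde c$ is a graph over an embedded curve $\gamma\subset C$. Shrinking the lobes shows that $\gamma$ is isotopic to the union of two adjacent lifts of $[-1,1]$. This union is the preimage under $w\colon C\to\C$ of the arc $[\zeta,0]\cup[0,\zeta']$, where $\zeta$ and $\zeta'$ are adjacent roots of $w^r+1$.

\subsubsection*{The twist}
Fix a loop of monic polynomials of degree $r$ with simple roots, based at $w^r+1$, whose roots perform a half twist along this arc. For $n\in\Z$, let $P_t$ run $n$ times around this loop, with $P_t=w^r+1$ for $|t|\geq\delta/3$. Let $\chi(u)\in[0,1]$ equal $1$ for $|u|\leq R$ and $0$ for $|u|\geq 3R/2$. Define $F_n=F_0$ away from $K$, and over $K$ put
\[
F_n=w^r+1-u^2+\chi(u)\bigl(P_t(w)-w^r-1\bigr).
\]
We take $R$ so large that $F_n$ has simple roots in $w$ when $|u|\geq R$. This choice does not depend on $n$. Let $Y_n=F_n^{-1}(0)$.

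\begin{lemma}\label{lem:twist}
The polynomial $F_n$ is positive. The manifold $Y_n$ is obtained from $Y_0$ by surgery on $T$ with slope $(1+\epsilon_1n)\fm+\epsilon_2n\,\fl'$, where the signs $\epsilon_1,\epsilon_2=\pm1$ do not depend on $n$.
\end{lemma}

\begin{proof}
Over $K$ the polynomial $F_n$ does not depend on $\theta$. By \eqref{eq:forms},
\begin{equation}\label{eq:unif}
d_SF_n\wedge\overline{d_SF_n}\wedge\omega=d_uF_n\wedge\overline{d_uF_n}\wedge d\theta\wedge dt ,
\end{equation}
where $d_u$ is the derivative in the $u$-plane and we use the trivial connection. Where $F_n=\del_wF_n=0$, we have $|u|<R$ and $F_n=P_t(w)-u^2$. There $u\neq0$, since $P_t$ has simple roots. So $d_uF_n=-2u\,du\neq0$, and $F_n$ is positive.

The curve $\{u^2=P_t(w)\}$ is the double cover of the $w$-plane branched at the roots of $P_t$, and the cut-off trivializes this family at infinity. The half twist lifts to the Dehn twist $\tau_\gamma$. Thus $Y_n$ is obtained by cutting $Y_0$ along $S^1\times\{0\}\times C$ and regluing by $\tau_\gamma^{\pm n}$. This is surgery on $S^1\times\{0\}\times\gamma$ with slope $\fm\pm n\fl$, where $\fl$ is the framing of $\gamma$ given by $C$.

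The vertical isotopy from $\{0\}\times\gamma$ to $\tilde c$ takes $\fl$ to the push-off of $\tilde c$ in the $t$-direction at constant $u$. The projection $\pi$ is a diffeomorphism near $\tilde c$, so we may compare $\fl$ and $\fl'$ on the knot $c\subset(-\delta,\delta)\times\C$. There $\fl$ is the blackboard framing of a diagram with one crossing, so it has linking number $\pm1$ with $c$. The push-off $\fl'$ lies in the plane of $c$ and has linking number $0$. Hence $\fl=\fl'\pm\fm$.
\end{proof}

For $r=2$ we take $P_t=w^2+e^{2\pi in\psi(t)}$, where $\psi$ increases from $0$ to $1$. Then $Y_n=\{w^2=b_n\}$ is the double cover branched along a symplectic surface $B(n)$. This surface is obtained from $B$ by inserting $n$ half twists between the two strands in $K$.

We also record a consequence of van Kampen's theorem. The fundamental group of $(Y_0\cap\pi^{-1}(K))\setminus T$ is generated by its two ends $t=\pm\delta/2$. Therefore
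\begin{equation}\label{eq:vK}
\text{if $Y_0\setminus\pi^{-1}(K)$ is simply connected, then so are $Y_0\setminus T$ and all $Y_n$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:P3} and its corollary}

\begin{proof}[Proof of Theorem \ref{thm:P3}]
Write $d=4r$ and take $(\ell,m)=(4r,r)$. By Lemma \ref{lem:B}, we may regard $S$ as a quartic in $\CP^3$. Its normal bundle $N$ has $c_1(N)=4H$, so $B$ is the zero set of a transverse section $b$ of $N^{\otimes r}$. We choose $b$ to be $u^2-1$ times a nowhere vanishing section near $K$. That section has an $r$-th root by Lemma \ref{lem:pi1}(2), so \eqref{eq:b} holds. By Lemmas \ref{lem:pos} and \ref{lem:twist}, after shrinking in the fiber direction, each $Y_n$ is a symplectic hypersurface of degree $d$ in $\CP^3$.

\emph{Homeomorphism type.} By Lemma \ref{lem:pi1}(1), the group $\pi_1(S\setminus(B\cup K))$ is generated by a meridian $\mu$. The subgroup defining the $r$-fold cover is generated by $\mu^r$, which dies when the ramification locus is put back. So all $Y_n$ are simply connected by \eqref{eq:vK}. Their total Chern class is $(1+H)^4/(1+dH)$. Thus they are spin, and they have the same Euler characteristic $e=d(d^2-4d+6)$ and signature $\sigma=d(4-d^2)/3$ as $Y^{\alg}_d$. The intersection forms are even and indefinite, hence isomorphic. By Freedman's theorem \cite{Fr}, $Y_n$ is homeomorphic to $Y^{\alg}_d$.

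\emph{Diffeomorphism type.} The exterior of $T$ has $b^+\geq b^+(Y_0)-1>1$. Applying Lemma \ref{lem:SW} to $(Y_0,\omega'_\eps)$ and the slope of Lemma \ref{lem:twist}, we get
\[
\|\SW(Y_n)\|\geq|n|-1 .
\]
Diffeomorphisms between the $Y_n$ preserve orientation, since $\sigma\neq0$. So there is an infinite set of odd $n\geq5$ for which the norms $\|\SW(Y_n)\|$ are distinct, and these $Y_n$ are pairwise non-diffeomorphic.

A complex structure on $Y_n$ would make it a minimal surface of general type. It could not induce the opposite orientation, because $-3\sigma>e$ would contradict the Bogomolov--Miyaoka--Yau inequality. So it would give $\|\SW(Y_n)\|=2$ by \cite{Wi}, which is false for $n\geq 5$.

\emph{Topological isotopy.} Let $r=2$ and let $n$ be odd. Then $B(n)$ is a connected surface of genus $129$ in the class $8H$. The group $\pi_1(S\setminus B(n))$ is a quotient of $G$, so it is finite cyclic. The same holds for a smooth algebraic curve $B_{\alg}\in|8H|$: by the Lefschetz theorem its meridian is central in the group of the complement, which it normally generates.

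We use Sunukjian's theorem \cite[Theorem 7.4]{Su}. It concerns two homologous locally flat surfaces of equal genus, with finite cyclic complement groups, in a closed simply connected $4$-manifold with $b_2>|\sigma|+2$. It says that they are topologically isotopic if their genus is not the least possible for such a surface. By Lee and Wilczy\'nski \cite{LW}, a class $v$ of divisibility $k$ is represented by such a surface of genus $g>0$ exactly when
\[
b_2+2g\geq\max_{0\leq j<k}\bigl|\sigma-2j(k-j)v^2/k^2\bigr| .
\]
For $v=8H$ this reads $g\geq61$. Since $22>16+2$ and $129>61$, an isotopy of $S$ through homeomorphisms carries $B(n)$ to $B_{\alg}$.

Lift this isotopy to unitary bundle maps of $N$ and cut it off radially. We obtain an isotopy of $\CP^3$ carrying $Y_n$ to $\{w^2=b'\}$, where $b'$ is a small continuous section with zero set $B_{\alg}$. Let $b''$ be a small holomorphic section with the same zero set. As $H^1(S\setminus B_{\alg};\Z)=0$, we can write $b''=e^hb'$ for a continuous function $h$ on $S\setminus B_{\alg}$.

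In the fiber over each point of $S\setminus B_{\alg}$, consider the disc of radius $2\max(|b'|,|b''|)^{1/2}$. Move the two square roots of $b'$ to those of $e^{\tau h}b'$, for $0\leq\tau\leq1$, by a radial homeomorphism followed by a rotation that tapers off to the identity on the boundary of the disc. The radius tends to zero at $B_{\alg}$, so this extends by the identity to an isotopy of $\CP^3$. It ends at $\{w^2=b''\}$. That surface is smoothly isotopic to the octic $\{f_4^2=\eps f_8\}$ for small $\eps$, where $f_4$ defines $S$ and $f_8$ cuts out $B_{\alg}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $Y_n\times(S^2)^k$ for the octics above. These hypersurfaces are topologically isotopic. The $Y_n$ are h-cobordant \cite{Wa}, so the products are diffeomorphic by the h-cobordism theorem. Hirschi and Wang \cite{HW} proved that simply connected symplectic $4$-manifolds with $b^+>1$ have the same Seiberg--Witten invariants if their products with $(S^2)^k$ are deformation equivalent. Our $Y_n$ have distinct norms $\|\SW(Y_n)\|$.
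\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

Let $X$ be a closed symplectic $6$-manifold. We now take $(\ell,m)=(1,3)$ and $r=2$, and we use both annuli $\A$ and $\A_*$. By Lemma \ref{lem:pi1}, the complement of $B\cup\A\cup\A_*$ is simply connected.

\subsubsection*{Step 1. A Liouville domain}
Each $B_i$ has positive self-intersection, and it stays connected when cut along $\del\A\cup\del\A_*$. So it has a $C^1$-small push-off $B_i'$ which meets it positively and transversely, and which points away from the annuli along their boundary circles. We take $B'=B_1'\sqcup B_2'$ so close to $B$ that it satisfies Lemma \ref{lem:B}(1) and misses the null-homotopies of Lemma \ref{lem:pi1}(2). We then choose $\delta$ and $R_0-1$ so small that $U$ and $U_*$ miss $B'$.

Since $[B']$ is dual to $2[\omega]$, a neighborhood of $B'$ is a disc bundle with
\[
\omega=d\bigl((\varrho-\tfrac1{4\pi})\vartheta\bigr),
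\]
where $\varrho$ is half the squared radius and $\vartheta$ is a connection form. By \cite[Lemma 2.3]{Go}, we can make $B$ a union of fibers near $B'$ through a symplectic isotopy which is supported near $B\cap B'$ and keeps $B$ transverse to $B'$. We carry $\omega'$ along by a corresponding ambient isotopy preserving $B'$. Then the signs of $\omega'$ on $B$ and $B'$ are unchanged.

The form $\omega$ is exact on $S\setminus B'$. Every real class of degree one on the normal circle bundle of $B'$ comes from $B'$, as the Euler numbers are nonzero. So $\omega$ has a primitive $\lambda_0$ on $S\setminus B'$ which near $B'$ equals $(\varrho-\frac1{4\pi})\vartheta$ plus the pull-back of a closed $1$-form on $B'$. We choose that $1$-form to vanish near $B\cap B'$.

For small $\varrho_0$, the complement $S_0$ of $\{\varrho<\varrho_0\}$ is then a simply connected Liouville domain. It has two boundary components $\del_1S_0$ and $\del_2S_0$, and its Liouville field $v_0$ is tangent to $B$ near them. The contact planes tend to $TB'$ as $\varrho_0\to0$. So we may assume
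\begin{equation}\label{eq:weak}
\lambda_0\wedge\omega'>0\ \text{ on }\del_1S_0,\qquad\lambda_0\wedge\omega'<0\ \text{ on }\del_2S_0 .
\end{equation}
Note that $\omega'$ is exact on $S_0$, since it is dual to $([B_1']-[B_2'])/2$.

\subsubsection*{Step 2. Hypersurfaces in the stabilization}
Let $\hat S_0$ be the completion of $S_0$, and extend $B\cap S_0$ cylindrically. As $B$ is homologous to $B'$, this surface is the transverse oriented zero set of a function $b\colon\hat S_0\to\C$. We arrange that $v_0(b)=b$ on the end and near $\del S_0$. By Lemma \ref{lem:pi1}(2), the quotient $b/(u^2-1)$ has winding number zero along $S^1$. So we can also arrange \eqref{eq:b} near both $K$ and $K_*$.

Give $\hat S_0\times\C$ the Liouville form $\lambda=\lambda_0+\eps\lambda_N$, where $N$ is the trivial bundle with the trivial connection. Let $\hat W=\{w^2=b\}$. Outside a compact set, $\hat W$ is tangent to the Liouville field. Let $W$ be its part over $S_0$. It has two boundary components $\del_1W$ and $\del_2W$, and it contains the tori $T$ and $T_*$ of Section \ref{sec:twist}.

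By Lemma \ref{lem:twist} we can choose $n_*=\pm1$ so that $n_*$ twists over $K_*$ give a slope $2\fm\pm\fl'$ on $T_*$. Let $\hat W_n$ and $W_n$ be obtained from $\hat W$ and $W$ by twisting $n_*$ times over $K_*$ and $n$ times over $K$.

A single small $\eps$ makes $\hat W$ and all the $\hat W_n$ symplectic. Indeed, on the end the two terms of \eqref{eq:pos} are homogeneous of the same degree. Over $K$, by \eqref{eq:unif}, they involve no $t$-derivative, so they depend on $n$ only through the point $e^{2\pi in\psi(t)}$ of the unit circle.

Define $\omega'_\eps$ on $W$ by \eqref{eq:second}, where now also $\kappa=1$ near $\del_1S_0$, $\kappa=-1$ near $\del_2S_0$, and $\kappa=0$ near $S^1\times c_*$. On $\del W$,
\[
\lambda\wedge\omega'_\eps=\pi^*(\lambda_0\wedge\omega')+\eps\bigl(\kappa\,\pi^*\lambda_0\wedge d\lambda_N+\lambda_N\wedge\pi^*\omega'\bigr)+O(\eps^2).
\]
The first term has the signs in \eqref{eq:weak} away from the ramification circles. Along those circles $\lambda_N=0$ and $\pi^*\lambda_0\wedge d\lambda_N>0$. So for small $\eps$, the form $\lambda\wedge\omega'_\eps$ is positive on $\del_1W$ and negative on $\del_2W$. We fix such an $\eps$.

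\subsubsection*{Step 3. Closing up}
Let $S^\circ\supset S_0$ be the complement of a small ball in $S$. It is spin and has a handle decomposition with one $0$-handle and only $2$-handles besides \cite{GS}. Hence $S^\circ\times D^2$ is a boundary sum of copies of $S^2\times D^4$, and it embeds in $\R^6$. Almost complex structures on it are determined up to homotopy by $c_1$. So the product structure, which has $c_1=0$, is homotopic to the one induced from $\R^6$. This gives a formal symplectic embedding of the exact manifold $S_0$ in $\R^6$.

Gromov's h-principle says that a formal symplectic embedding of an open manifold, of positive codimension and respecting the classes of the forms, can be deformed to a symplectic embedding \cite[Theorem 12.1.1]{EM}. Thus $S_0$ embeds symplectically in $\R^6$. The normal bundle is trivial because $c_1(S_0)=0$, so a neighborhood of $S_0\times\{0\}$ in $\hat S_0\times\C$ embeds too. Using the Liouville flow and dilations of $\R^6$, we can embed any Liouville subdomain $V\subset\hat S_0\times\C$ in the given Darboux ball of $X$, up to scaling the form.

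Take $V$ so large that its interior contains $W$ and all $W_n$. Proposition \ref{prop:close}, applied to $w^2-b$, gives a closed symplectic hypersurface of $X$ which agrees with $\hat W$ on a compact domain containing these sets. Let $Y$ be its component containing $W$, and put
\[
Y_n=(Y\setminus W)\cup W_n .
\]
These are connected symplectic hypersurfaces. They coincide outside the ball, so they are homologous. In $\CP^3$ any two symplectic hypersurfaces intersect, so there is only one component, and Proposition \ref{prop:close} gives every large degree.

\subsubsection*{Step 4. Homeomorphism type}
Let $\nu B$ be a tubular neighborhood of $B$ containing $B'$ as a section. The complement of $\nu B\cup\A\cup\A_*$ is simply connected. A generic fiber of $\nu B_i$ meets $B\cup B'$ in two points. Hence the fundamental group of $\nu B_i\setminus(B\cup B'\cup\A\cup\A_*)$ is generated by loops in the boundary together with one meridian $\mu_i$ of $B_i$, taken in any generic fiber. So $\mu_1$ and $\mu_2$ generate $\pi_1(S_0\setminus(B\cup K\cup K_*))$.

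Take $\mu_1$ and $\mu_2$ in the two ends of $K_*$. Putting back $K_*$ with its half twist adds no generator and identifies $\mu_1$ with $\mu_2$. So the complement of the branch curve of $W_0$ in $S_0\setminus K$ has cyclic group, generated by a meridian. As in the proof of Theorem \ref{thm:P3}, it follows from \eqref{eq:vK} that $W_0\setminus T$ is simply connected. By Lemma \ref{lem:homeo}, infinitely many of the $W_n$ are homeomorphic relative to their boundary. The corresponding $Y_n$ are homeomorphic.

\subsubsection*{Step 5. Diffeomorphism type}
By Step 2, the forms $\omega'_\eps$ near $\del_1W$ and $-\omega'_\eps$ near $\del_2W$ are exact and positive on the contact planes of $\lambda$. Such a form extends over a collar so as to equal any sufficiently large multiple of $d\lambda$ at the new boundary \cite[Proposition 4.1]{El}. We obtain a symplectic form $\omega''$ on $W$ which equals $\omega'_\eps$ near $T\cup T_*$, equals $\Gamma\,d\lambda$ near $\del_1W$, and equals $-\Gamma\,d\lambda$ near $\del_2W$, for a constant $\Gamma>0$.

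Take two copies $W^\pm$ of $W$, with the forms $\pm\omega''$. Take two copies $C^\pm$ of the closure of $Y\setminus W$, with $\pm$ the multiple of the induced form that restricts to $\Gamma\,d\lambda$. Glue $\del_1W^\pm$ to $C^\pm$ and $\del_2W^\pm$ to $C^\mp$. The result is a symplectic manifold which is an unramified double cover of $Y$. Let $\tilde Y$ be one of its components. The lifts of $T$ and $T_*$ to $\tilde Y$ are Lagrangian.

The exterior of these lifts has $b^+>1$. To see this, consider the tori $\{x=y=\frac14\}$ and $\{\theta=\frac14,\ z=0\}$. Their images in $S$ have nonzero intersection number, and they lie in the simply connected complement of $\nu B\cup K\cup K_*$. So they carry a class of positive square, and this class has two disjoint lifts to $W$.

Performing the surgeries of Lemma \ref{lem:twist} on all the lifts gives a connected cover $\tilde Y_n$ of $Y_n$ of degree at most $2$. By Lemma \ref{lem:SW} and the choice of $n_*$,
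\[
\|\SW(\tilde Y_n)\|\geq|n|-1 .
\]
A closed manifold has finitely many connected covers of degree at most $2$, each with at most two orientations. Hence each diffeomorphism type contains only finitely many $Y_n$. Together with Step 4, this proves the theorem. \qed

\appendix

\section{Closing up a Liouville hypersurface}\label{app}

\begin{proposition}\label{prop:close}
Let $(X,\omega)$ be a closed symplectic $6$-manifold, and let $(V,\lambda)$ be a simply connected Liouville domain of dimension $6$ embedded symplectically in a Darboux ball of $X$. Let $W$ be the transverse zero set of a function $\sigma\colon V\to\C$. Assume that $W$ is symplectic, that $d\sigma$ preserves the orientation of its symplectic normal planes, and that $W$ is tangent to the Liouville field near $\del V$. Then for every compact $V_0\subset\operatorname{Int}V$ there is a closed symplectic hypersurface $Y\subset X$ with $Y\cap V_0=W\cap V_0$. If $[\omega]$ is integral, then $Y$ can be taken dual to $k[\omega]$ for every large $k$.
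\end{proposition}

We need approximately holomorphic sections which are transverse along real submanifolds. Results of this kind are due to Mohsen \cite{Mo}. The case we need only requires a $1$-jet to avoid zero, as in Auroux's simplification \cite{Au02} of Donaldson's argument, and we include a proof.

\begin{lemma}\label{lem:LLL}
Let $J$ be compatible with $\omega$, with associated metric $g$, and let $L\to X$ be a Hermitian line bundle with curvature $-i\omega$. Let finitely many pairs $(M,E)$ be given, where $M\subset X$ is a closed submanifold and $E\subset TX|_M$ is a complex subbundle with $\dim M\leq2\operatorname{rank}_\C E+1$. Then there are $C,\eta>0$ and, for each large $k$, a section $f$ of $L^{\otimes k}$ such that, in the metric $kg$,
\[
|f|,\ |\nabla f|,\ |\nabla^2f|\leq C,\qquad|\bar\del f|\leq Ck^{-1/2},\qquad|f|+\bigl|\del f|_E\bigr|\geq\eta\ \text{ on each }M .
\]
\end{lemma}

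\begin{proof}
Distances are measured in $kg$, and constants do not depend on $k$ or $\eta$. For each point $p$, multiply Donaldson's peak section \cite{Do} by $1$ and by the three local complex coordinates. This gives four sections $f_{p,j}$ which satisfy the first four bounds with an additional Gaussian decay in the distance from $p$. On the unit ball about $p$, their jets $(f_{p,j},\del f_{p,j})$ form a basis with uniformly bounded inverse.

Let $p$ range over a maximal $1$-separated set, and put $f=\sum c_{p,j}f_{p,j}$, where the $c_{p,j}$ are independent and uniformly distributed in the unit disc. The first four bounds always hold. In particular, the norm of the jet $(f,\del f|_E)$ has a uniform Lipschitz constant $C_0$ on $M$.

Let $\eta$ be small and $D=\log(1/\eta)$. On the unit ball about $p$, the terms centered farther than $D$ from $p$ contribute less than $\eta$ to the jet. Choose a maximal $\eta$-separated subset of each $M$. Call $p$ \emph{bad} if, at some point of one of these subsets in the unit ball about $p$, the jet of the remaining terms has norm less than $(C_0+2)\eta$. Condition on all coefficients except the $c_{p,j}$. This shows that $p$ is bad with probability at most a constant times
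\[
\sum_{(M,E)}\eta^{-\dim M}\,\eta^{2\operatorname{rank}_\C E+2}=O(\eta).
\]
This event is independent of the collection of events at points farther than $2D$ from $p$, which leaves $O(D^6)$ points. Since $\eta D^6\to0$ as $\eta\to0$, the Lov\'asz local lemma \cite[Chapter 5]{AS} gives coefficients for which no point is bad. Then the jet has norm at least $\eta$ on each $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:close}]
Choose a hypersurface $M$ close to $\del V$ and transverse to the Liouville field, and put $\alpha=\lambda|_M$ and $\xi=\ker\alpha$. Then $M_W=M\cap W$ is a contact submanifold, with contact structure $\xi_W$. After a $C^0$-small change of $M$, which multiplies $\alpha$ by a function with prescribed normal derivative along $M_W$, the Reeb field is tangent to $M_W$. Take a collar $[-\tau_0,\tau_0]\times M$, disjoint from $V_0$, on which $\lambda=e^\tau\alpha$ and $W=[-\tau_0,\tau_0]\times M_W$.

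Choose a compatible $J$ which on the collar takes $\del_\tau$ to the Reeb field, preserves $\xi$ and $TW$, and makes $d\sigma$ complex linear along $W$. On the collar we then have
\begin{equation}\label{eq:sigma}
|\bar\del\sigma|+|\del_\tau\sigma|\leq C|\sigma| .
\end{equation}
If $[\omega]$ is irrational, replace $\omega$ by a nearby rational form and $J$ by a nearby compatible structure, without changing either on the Darboux ball. The new $J$ is tamed by the original form. Outside the ball, our hypersurfaces will have tangent spaces converging to $J$-complex ones, so they will be symplectic for the original form too. After scaling, we may therefore assume that there is a line bundle $L$ with curvature $-i\omega$.

As $V$ is simply connected, $L|_V$ has a unitary trivialization in which $\nabla=d-i\lambda$. Let $\varphi$ be a function on $V$ equal to $e^\tau-1$ on the collar, and let $\mathbf e=e^{-k\varphi}$, regarded as a section of $L^{\otimes k}|_V$. On the collar $\lambda=-d\varphi\circ J$, so
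\[
\nabla\mathbf e=-2k\,\del\varphi\otimes\mathbf e ,
\]
and $\mathbf e$ is exactly holomorphic there.

Let $f$ be given by Lemma \ref{lem:LLL} for the pairs $(X,TX)$, $(M,\xi)$ and $(M_W,\xi_W)$. From now on, norms use the fixed metric $g$, so that $|\nabla f|\leq Ck^{1/2}$ and $|\bar\del f|\leq C$. Define
\[
s_k=\chi_+\sigma\mathbf e+\chi_-f .
\]
Here $\chi_+$ is $1$ inside $\{\tau=\tau_0/2\}$ and $0$ outside $\{\tau=\tau_0\}$, while $\chi_-$ is $0$ inside $\{\tau=-\tau_0\}$ and $1$ outside $\{\tau=-\tau_0/2\}$. Inside the collar's inner boundary, $s_k^{-1}(0)$ equals $W$. We check that it is symplectic elsewhere for large $k$. Recall that $|\bar\del s_k|<|\del s_k|$ along the zero set suffices.

Where $\varphi\leq-2k^{-1}\log k$ in the collar, the function $s_k/\mathbf e$ is $O(k^{-1})$-close to $\sigma$ in $C^1$. So its zero set is symplectic there. Where $\varphi\geq2k^{-1}\log k$ in the collar, and beyond the collar, $s_k$ is $O(k^{-1})$-close to $f$ in $C^1$. So at its zeros $|\del s_k|\geq\frac12\eta k^{1/2}$ and $|\bar\del s_k|\leq C$.

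It remains to treat a zero with $|\varphi|\leq2k^{-1}\log k$. At such a point $\sigma\mathbf e=-f$, and hence
\[
\nabla s_k=d\sigma\otimes\mathbf e+2k\,\del\varphi\otimes f+\nabla f .
\]
By \eqref{eq:sigma}, $|\bar\del s_k|\leq C$. It is enough to show that $|\nabla s_k|$ is at least a fixed positive multiple of $k^{1/2}$. Let $A$ be a large constant. There are three cases.

\begin{enumerate}
\item Suppose $|f|\geq Ak^{-1/2}$. Evaluate $\nabla s_k$ on $\del_\tau$. The first term is $O(|f|)$ by \eqref{eq:sigma}, the second has norm $ke^\tau|f|$, and the third is at most $Ck^{1/2}$. The second term dominates.
\item Suppose $|f|<Ak^{-1/2}$ and $|\mathbf e|\leq k^{1/4}$. The point is at distance $o(k^{-1/2})$ from $M$, so $\bigl|\nabla f|_\xi\bigr|\geq\frac12\eta k^{1/2}$. On $\xi$ the second term vanishes and the first is $O(k^{1/4})$.
\item Suppose $|f|<Ak^{-1/2}$ and $|\mathbf e|>k^{1/4}$. Then $|\sigma|<Ak^{-3/4}$, so the point is at distance $o(k^{-1/2})$ from $M_W$. The plane field $\xi\cap\ker d\sigma$ is a smooth extension of $\xi_W$ near $M_W$. On it the first two terms vanish, and $\nabla f$ has norm at least $\frac12\eta k^{1/2}$.
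\end{enumerate}
Thus $Y=s_k^{-1}(0)$ is a symplectic hypersurface for all large $k$. It is dual to $k\,c_1(L)$ and agrees with $W$ on $V_0$.
\end{proof}

\end{document}
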